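# The scaling limit of causal quadrangulations and triangulations: a renormalization approach

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the scaling limit of the graph metric for two families of random planar maps: the quadrangulations in which the distance to the root has a single local maximum, and the causal triangulations. Seen from a vertex at height $r$, with distances measured in units of $r/(\log r)^{3/2}$, these maps converge to a flat cylinder of random circumference. The metric of this cylinder is not Riemannian. It is given by the norm $\nu(x,y)=\mathbb E|y+xG|$, where $G$ is a standard Gaussian variable. The limit is the same for both families and for all critical Galton–Watson weights with an exponential moment. We first show that the metric evolves from one scale to the next according to a variational problem for a curve in a Brownian potential. The norm $\nu$ is a self-similar solution of this evolution, which gives matching upper and lower bounds in every direction.

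## 1. Introduction

The geometry of large random planar maps is understood at two levels. Bijections with labelled trees give exact formulas for the distances to one marked vertex [3]. The metric as a whole is described by a scaling limit, which for uniform quadrangulations is the Brownian sphere [11, 14].

One way to leave this universality class is to give a special weight to the *local maxima* of the distance to the root. This ensemble was introduced by Ambjørn and Budd [1], and its slice generating functions were studied through continued fractions by Fusy and Guitter [9]. When the weight tends to $0$, a single local maximum remains and the quadrangulation is called *causal*. Adding a diagonal to each face then gives the causal triangulations of Ambjørn and Loll [2]. For these maps the first level of understanding was reached long ago, since the vertices at a given distance from the root form one generation of a Galton–Watson tree [6, 8]. This says little, however, about the distance between two vertices at comparable heights.

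The main progress on that question is due to Curien, Hutchcroft and Nachmias [5]. They proved that the level at height $r$ has diameter $o(r)$, and at least $re^{-C\sqrt{\log r}}$. In particular, dividing distances by $r$ collapses the map onto a half-line. To our knowledge, no non-degenerate limit of the graph metric has been identified at any scale.

Our main tool comes from another subject. The competition between the length of a planar curve and the noise that it encloses was analysed by Leighton and Shor for matchings [12], and by Ding and Wirth for the random field Ising model [7]. Otto, Palmieri and Wagner [16] studied a linearized version, a curve in a Brownian potential, and proved that each scale contributes a deterministic amount $\alpha$ to the optimum. See [15] for a quantitative form and [4] for the related isoperimetric problem.

This paper has two goals. The first is to prove a shape theorem for causal maps, with an explicit limit shape. The second is to deduce their scaling limit. Unlike in the works just cited, there is no ambient plane here, and the noise has to be extracted from the geometry itself. Its cumulative effect is not a small correction, since it erases all memory of the microscopic horizontal length.

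We proceed as follows. Sect. 2 defines the maps and states the results. Sect. 3 cuts the maps into independent slices along geodesics. Sect. 4 recalls the result of [16], explains where the norm comes from and states an estimate suited to an induction on scales. The induction step is performed in Sect. 5, and the theorems are deduced in Sect. 6. Sect. 7 lists some open questions. Two auxiliary proofs are given in Appendices A and B.

## 2. Causal maps and their scaling limit

### 2.1. Two families of maps built from a tree

Throughout, $\mu$ is a law on $\{0,1,2,\dots\}$ with mean $1$, variance $\sigma^2>0$ and a finite exponential moment. Let $\zeta(j,r)$, for $j\ge1$ and $r\in\mathbb Z$, be independent variables of law $\mu$, and set
$$\xi(j,r)=\zeta(j,r)-1,\qquad \Phi_r(j)=\zeta(1,r)+\dots+\zeta(j,r).$$
The *half-plane map* $\mathbb H$ has one vertex $(j,r)$ for each abscissa $j\ge0$ and each height $r\in\mathbb Z$. A vertical edge joins $(j,r)$ to $(j',r+1)$ whenever
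$$\Phi_r(j)\le j'\le\Phi_r(j+1),\tag{1}$$
and a horizontal edge joins $(j,r)$ to $(j+1,r)$. We treat two metrics simultaneously, and denote either by $d$.

✓ *First family: triangulations.* All edges have length $1$.

✓ *Second family: quadrangulations.* The horizontal edges are erased. Since the endpoints of such an edge have a common neighbour, we may instead keep it and give it length $2$.

Reading $\zeta(j,r)$, for $r\geq 0$, as the number of children of the $j$-th individual of generation $r$, we get a sequence of Galton–Watson trees. The first one has generation sizes $L_0=1$ and $L_{r+1}=\Phi_r(L_r)$. Keep the vertices with $0\le j\le L_r$, from height $0$ up to the first height where $L_r=0$. Glue the two sides by identifying $(0,r)$ with $(L_r,r)$, and collapse the triangle resting on level $0$. This gives the causal map of the tree. We call the glued sides its *seam*.

We write $M_n$ for this map when the tree is conditioned to have $n$ edges, for those $n$ where this is possible. We write $M_\infty$ for it when the tree is conditioned to survive. For $\mu(i)=2^{-i-1}$, the quadrangulation $M_n$ is uniform among rooted quadrangulations with $n$ faces and one local maximum [1], and the triangulation $M_\infty$ is the uniform infinite causal triangulation [8].

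### 2.2. The limit shape and the limit space

Let $G$ be a standard Gaussian variable, with density $\varphi$. Let $\alpha\in(0,\infty)$ be the constant of [16], whose definition is recalled in (6). Define
$$\nu(x,y)=\mathbb E|y+xG|,\qquad K_*(L)=\sigma^2\Big(\frac{2\alpha}{3}\log L\Big)^{3/2},\qquad w(L)=\frac{L}{K_*(L)}.$$
The function $\nu$ is a norm, and
$$\max\big(|y|,\sqrt{2/\pi}\,|x|\big)\le\nu(x,y)\le|y|+|x|,\qquad \partial_x\nu(1,s)=\partial_y^2\nu(1,s)=2\varphi(s).\tag{2}$$

**Theorem 1 (limit shape).** *Let $A\ge1$ and $\varepsilon>0$. For $L$ large enough, with probability at least $1-L^{-A}$, all vertices of $\mathbb H$ with $j,j'\le AL$ and $|r|,|r'|\le Aw(L)$ satisfy*
$$\left|\frac{d\big((j,r),(j',r')\big)}{w(L)}-\nu\Big(\frac{j-j'}{L},\frac{r-r'}{w(L)}\Big)\right|\le\varepsilon .$$

Let $\mathcal C_\ell$ be the quotient of the normed plane $(\mathbb R^2,\nu)$ by the translation $(x,y)\mapsto(x+\ell,y)$. Let $\Gamma$ have density $xe^{-x}$ on $(0,\infty)$.

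**Theorem 2 (scaling limit).**

*(i) Point $M_\infty$ at the vertex $(0,r)$ and multiply its distances by $(\frac{2\alpha}{3}\log r)^{3/2}/r$. As $r\to\infty$, this space converges in law to $\mathcal C_{\Gamma/2}$ in the pointed Gromov–Hausdorff topology.*

*(ii) Let $A\ge1$ and $\varepsilon>0$. For $n$ large enough, with probability at least $1-n^{-A}$, the following holds at every level $r$ of $M_n$ with $L_r\ge n^\varepsilon$. On the vertices with $|r'-r|\le Aw(L_r)$, equipped with the distance $d/w(L_r)$, the map*
$$(j,r')\mapsto\Big(\frac j{L_r},\frac{r'-r}{w(L_r)}\Big)\in\mathcal C_1$$
*changes distances by at most $\varepsilon$.*

In (i), neither the limit nor the normalization depends on $\mu$ or on the family. In particular, the diameter of level $r$ in $M_\infty$, called its girth in [5], satisfies
$$\frac{(\log r)^{3/2}}{r}\,\mathrm{Girth}_r\ \xrightarrow{\ (d)\ }\ \Big(\frac{3}{2\alpha}\Big)^{3/2}\frac{\Gamma}{\sqrt{8\pi}}.\tag{3}$$
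We also obtain the volume of balls. Let $V$ be a uniform vertex of $M_n$, and let $n^\varepsilon\le\varrho\ll\sqrt n/(\log n)^{3/2}$. Then
$$\frac{\#\{V':d(V,V')\le\varrho\}}{\varrho^2K_*(\varrho)}\ \xrightarrow{\ \mathbb P\ }\ \int_{\mathbb R}\frac{ds}{\nu(1,s)^2}.\tag{4}$$

## 3. Slice decomposition along rays

### 3.1. Rays and slices

The *ray* from $(j,r_0)$ is the path $(N(r),r)_{r\ge r_0}$ with $N(r_0)=j$ and $N(r+1)=\Phi_r(N(r))$. It is a geodesic, and
$$N(r+1)-N(r)=\sum_{i\le N(r)}\xi(i,r).\tag{5}$$
Two rays may merge but never exchange their order. We use two further facts about the part of $\mathbb H$ at heights $r\ge r_0$.

First, by (1), the vertical edges between two given levels form a chain for the coordinatewise order on pairs $(j,j')$. A path therefore cannot change sides of a ray without meeting it. For the same reason, replacing each abscissa $j$ along a path by $\min(j,N(r))$, or by $\max(j,N(r))$, gives a path which is no longer and has the same heights. We call this *pushing* the path to one side of the ray.

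Second, the part on or to the right of a ray, with abscissas counted from the ray, is built from the variables $\zeta(N(r)+\cdot\,,r)$. Since $N(r)$ depends only on lower levels, it has the same law as the part of $\mathbb H$ at heights $r\ge r_0$. We call it the *copy* to the right of the ray. Rays issued from given vertices of one level cut the map into *slices*. These are built from disjoint sets of trees, so they are independent.

### 3.2. Two concentration estimates

**Lemma 3.** *Let $\phi(j,r)$, $|r|\le W$, be coefficients bounded by $4$, where $\phi(\cdot,r)$ is determined by the variables at heights less than $r$. Let $0<v\le M$. Outside an event of probability $2e^{-v}$, if at most $M$ coefficients are non-zero, then*
$$\max_{r_1}\Big|\sum_{r\le r_1}\sum_j\phi(j,r)\xi(j,r)\Big|\le C\sqrt{Mv}.$$

*Proof.* We have $\mathbb Ee^{\lambda\xi}\le e^{C\lambda^2}$ for small $|\lambda|$. Hence $\exp(\lambda\sum\phi\xi-C\lambda^2\#\{\phi\ne0\})$, computed level by level, is a supermartingale. Apply the maximal inequality with $\lambda=\pm c\sqrt{v/M}$. ∎

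**Lemma 4.** *Let $W\geq1$ be an integer and $4\le\rho\le k$. Outside an event of probability $C(k/\rho)\exp(-c\rho^2/(kW))$, every ray issued from a vertex $(j,r)$ with $j\le4k$ and $|r|\le W$ keeps its abscissa within $\rho$ of $j$ up to height $W$.*

*Proof.* Take the ray from $(j,-W)$ with $j\le6k$, and stop it once its abscissa has moved by more than $\rho/4$. By (5) and Lemma 3 with $M=14kW$, it is stopped by height $W$ with probability at most $2\exp(-c\rho^2/(kW))$. Apply this to all multiples $j\le 6k$ of $\lceil\rho/4\rceil$. Any ray of the statement stays between two consecutive such rays. ∎

## 4. Getting the limit shape from a curve in a Brownian potential: generalities

### 4.1. The variational problem

Let $p$ be a power of $2$ and let $B_1,B_2,\dots$ be independent two-sided standard Brownian motions. For $h=(h_0,\dots,h_p)\in\mathbb R^{p+1}$ with $h_0=h_p=0$, set
$$\mathcal B(h)=\sum_{i=1}^{p-1}B_i(h_i),\qquad\mathcal E(h)=\frac12\sum_{i=1}^p(h_i-h_{i-1})^2 .$$
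Theorem 2 of [16] gives a constant $\alpha>0$ such that, in $L^1$ as $p\to\infty$,
$$\frac{\max_h(\mathcal B-\mathcal E)}{p\log p}\to\alpha,\qquad\frac{\sup_{\mathcal E\le p}\mathcal B}{p(\log p)^{3/4}}\to4\Big(\frac\alpha3\Big)^{3/4}.\tag{6}$$
Put $b_*=\frac23\alpha\sigma^{4/3}$, so that $K_*(L)=(b_*\log L)^{3/2}$. Appendix A derives the following consequence of (6). For fixed $\lambda>0$, uniformly in $v\ge\log p$ as $p\to\infty$, we have with probability at least $1-e^{-v}$
$$\mathcal M(\lambda):=\frac1p\max_h\big(\sigma\mathcal B-\lambda\mathcal E\big)=\tfrac32\,b_*\lambda^{-1/3}\log p+o(v).\tag{7}$$

### 4.2. Where the norm comes from

This subsection is heuristic and is not used in the proofs. Suppose that, at scale $e^N$, a straight path with $x$ horizontal steps and height difference $t$ can be shortened to length $F_N(x,t)$. Displace the path vertically by a function $g$. By (5), its number of horizontal steps changes by the signed sum of the $\xi$'s in the swept region. The change of slope costs $\frac12x\,\partial_t^2F\int g'^2$. Optimizing as in (6) suggests
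$$\partial_NF=-\alpha\,x\,(\sigma\,\partial_xF)^{4/3}\,(x\,\partial_t^2F)^{-1/3},\qquad F_N(0,t)=|t|.$$
This has the solution $F_N(x,t)=\nu(x/K,t)$, provided that $\partial_x\nu=x\,\partial_y^2\nu$ and $dK/dN=\alpha\sigma^{4/3}K^{1/3}$. The first condition is the heat equation, started from $|y|$. The second is solved by $K=(b_*N)^{3/2}$.

### 4.3. The estimate to be propagated

Fix $\varepsilon\in(0,\frac12)$ and a sign. The upper sign will give upper bounds on distances, and the lower sign lower bounds. Given large parameters $K_0$ and $k_0$, set
$$\gamma=1\pm\varepsilon,\qquad b=(1\mp\varepsilon)b_*,\qquad K=K(k)=\big(K_0^{2/3}+b\log(k/k_0)\big)^{3/2}\quad(k\ge k_0).$$
Let $p=p(k)$ be the largest power of $2$ not exceeding $K^{1/100}$. An integer $k\ge k_0$ is *admissible* if $p(k)$ divides it.

For $t\in\mathbb Z$, let $D(k,t)$ be the least length of a path from $(0,t)$ to $(k,0)$ whose heights stay within $2k/K$ of the interval between $0$ and $t$. Following the left boundary first gives
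$$|t|\le D(k,t)\le|t|+D(k,0)\le|t|+2k.\tag{8}$$

We compare $D$ with $\nu$ evaluated at a corrected horizontal length. Write $I_{y,y'}(r)=\mathbf 1_{r\ge y}-\mathbf 1_{r\ge y'}$, and let $f(j)=t(1-j/k)$ be the *chord*. The *chord length* $x=x(k,t)$ is the point of $[k/2,2k]$ closest to
$$k+\sum_{j=1}^k\sum_rI_{0,f(j)}(r)\,\xi(j,r).\tag{9}$$
Finally, set
$$Z(k,t)=\pm\frac{K^{5/3}}{k}\Big(D(k,t)-\gamma\,\nu(x/K,t)\Big).$$

**Proposition 5.** *For every sufficiently large $\beta$ there exist $K_0$ and $k_0$ such that, for all admissible $k$,*
$$\mathbb P\big(Z(k,t)>u\big)\le e^{-\beta u}\qquad\text{for all }t\in\mathbb Z,\ u\ge0.\tag{10}$$

The height constraint plays no role for the lower sign. Indeed, a path violating it has length more than $|t|+4k/K>\gamma\nu(x/K,t)$. For that sign, *every* path from $(0,t)$ to $(k,0)$ therefore has length at least
$$\gamma\,\nu(x/K,t)-kK^{-5/3}Z(k,t)^+.\tag{11}$$

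We choose $\beta$ first, then $K_0$, then $k_0$ and a threshold $k_1$:

- For the lower sign, $k_0=K_0^{1.9}$ and $k_1=K_0^{1.95}$.
- For the upper sign, $k_0\ge K_0^{1.9}$ is large and $k_1=K_0^6k_0$.

When $K_0$ is large, $K\le2K_0$ on $[k_0,k_1]$ and $k/K^5$ is increasing. In particular $k\ge K^{1.9}$ for all $k\ge k_0$. The range $k\le k_1$ is treated in Appendix B.

## 5. Going from one scale to the next

Let $k>k_1$ be admissible, and assume (10) for all smaller admissible integers. In this section the constants $c,C$ depend only on $\mu$ and $\varepsilon$. The symbol $o(\cdot)$ refers to $K_0\to\infty$ with $\mu,\varepsilon,\beta$ fixed, uniformly in all other variables, including $k_0$.

### 5.1. Steep chords and large deviations

Put $R=4/\varepsilon$, and suppose $|t|\ge Rk/K$. For the lower sign, $\gamma\nu(x/K,t)\le(1-\varepsilon)(|t|+2k/K)\le|t|$, so $Z\le0$. For the upper sign, (2) and (8) give
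$$D(k,t)-\gamma\nu(x/K,t)\le D(k,0)-4k/K,$$
so $Z(k,t)\le Z(k,0)$. We may thus assume $|t|\le Rk/K$.

We next prove (10) for $u\ge C_1K^{2/3}$, with $C_1$ a large constant. For the lower sign this is clear, since $Z\le2K^{2/3}$. For the upper sign we have $Z\le K^{5/3}D(k,0)/k\le2K^{5/3}$, so it suffices to show
$$\mathbb P\big(D(k,0)>C_1k/K\big)\le e^{-K^3/2}.\tag{12}$$

Let $D_l^+$ be the distance from $(0,0)$ to $(l,0)$ using only non-negative heights. Take $l=\lfloor k/K^5\rfloor\ge k_0$ and an admissible $k'\in[2l,3l]$. Then $K(k')\sim K$, and $r=\lceil2k'/K(k')\rceil$ is $O(l/K)$.

Climb the left boundary to height $r$, then follow the optimal constrained path to $(k',r)$. This path stays at non-negative heights, and its mean length is $O(l/K)$ by (10). By Chebyshev's inequality, the ray from $(l,0)$ passes to the left of $(k',r)$ with probability $1-O(1/K)$. In that case, push the path to the left of the ray and descend along the ray. Otherwise, use $D_l^+\le2l$. We obtain $\mathbb ED_l^+\le Cl/K$.

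Now $D(k,0)$ is at most $2l$ plus a sum of $\lfloor k/l\rfloor$ independent copies of $D_l^+$, all lying in $[0,2l]$. Hoeffding's inequality gives (12).

### 5.2. Replacing paths by polygons

From now on, $|t|\le Rk/K$ and $u\le C_1K^{2/3}$. Set
$$\theta=K^{-1/3},\quad m=\frac kp,\quad W=\Big\lceil(R+4)\frac kK\Big\rceil,\quad v=\beta u+6\log K,\quad\rho=C_2\,k\sqrt{v/K},$$
with $C_2$ a large constant. Let $\eta$ be the largest power of $2$ not exceeding $kK^{-1.8}$. It is a multiple of $p$. Since $v=O(\beta K^{2/3})$,
$$\rho/m=o(1/p),\qquad(\rho/m)^2=o(v\theta^2),\qquad p\eta=o(kK^{-5/3}).\tag{13}$$
We shall discard events of total probability $O(K^5e^{-v})\le e^{-\beta u}$, and show that $Z(k,t)\le u$ on what remains.

For $0\le i\le p+1$, let $\Lambda_i$ be the ray from $(im,-W)$, with abscissas $N_i(r)$. By Lemma 4 we may assume
$$|N_i(r)-im|\le\rho\qquad\text{for all }i\text{ and all }|r|\le W.\tag{14}$$

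A *polygon* is a sequence of heights
$$t_i=\lceil f(im)\rceil+g_i\quad(0\le i\le p),\qquad g_i\in\eta\mathbb Z,\quad g_0=g_p=0,\quad|t_i|\le(R+3)k/K .$$
Its vertices are $(N_i(t_i),t_i)$ for $i<p$, followed by $(k,0)$. We put $h_i=g_i/(m\theta^4)$.

Let $k_i^*$ be the abscissa of the $i$-th vertex counted from $\Lambda_{i-1}$, and let $k_i=\eta\lfloor k_i^*/\eta\rfloor$. By (14), $k_i=m+O(\rho)$, so $k_i\in[m/2,3m/2]$. All multiples of $\eta$ in this interval are admissible and smaller than $k$. For each $i$, the triple $(t_{i-1},t_i,k_i)$ has at most $K^4$ possible values.

Consider the copy to the right of $\Lambda_{i-1}$, with heights counted from $t_i$. Up to $\eta$ horizontal steps, the $i$-th side of the polygon goes from $(0,t_{i-1}-t_i)$ to $(k_i,0)$ in this copy. Let $x_i$ be its chord length.

Let $Y_i$ be the maximum of $Z(k',t_{i-1}-t_i)^+$, computed in these copies, over all possible triples $(t_{i-1},t_i,k')$. These variables involve only heights in $[-W,W]$. We set $Y_i=0$ instead if $N_{i+1}(r)-N_{i-1}(r)<3m/2$ for some $|r|\le W$, which does not occur under (14).

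With this convention $Y_i$ depends only on the two slices between $\Lambda_{i-1}$ and $\Lambda_{i+1}$, because paths can be pushed to the left of $\Lambda_{i+1}$. The $Y_i$ of a given parity are therefore independent. By induction $\mathbb P(Y_i>y)\le K^4e^{-\beta y}$, so $\mathbb Ee^{\beta Y_i/2}\le2K^2$. The Cauchy–Schwarz inequality gives $\mathbb E\exp(\frac\beta4\sum_{i=1}^p Y_i)\le(2K^2)^{p/2}$. We may thus assume
$$\frac1p\sum_{i=1}^pY_i\le\frac4\beta\log K+o(v).\tag{15}$$

To each polygon we associate the quantity
$$\Delta=\frac{K^{5/3}}k\Big(\sum_{i=1}^p\nu\big(x_i/K(k_i),\,t_{i-1}-t_i\big)-\nu(x/K,t)\Big).$$
We claim that
$$Z(k,t)\le\pm\gamma\Delta+\frac8\beta\log K+o(v)\tag{16}$$
in each of the following two situations.

✓ *Upper sign: for every polygon with $\max_i|g_i|\le k/K$.* Concatenate the optimal paths of the $p$ sides, adding at most $\eta$ horizontal edges to each. The resulting path obeys the height constraint of $D(k,t)$. Then (16) follows from (13), (15) and $k_iK(k_i)^{-5/3}\le2mK^{-5/3}$.

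✓ *Lower sign: for at least one polygon, whenever $Z(k,t)>0$.* The optimal path then has length at most $(R+2)k/K$, which also bounds its heights. It meets $\Lambda_1,\dots,\Lambda_{p-1}$ in this order. Moving each first meeting point by at most $\eta$ along its ray gives a polygon. After adding $O(\eta)$ edges and pushing to the right of $\Lambda_{i-1}$, we may apply (11) to the $i$-th piece of the path. Summing over $i$ gives (16) as before.

### 5.3. The noise enclosed by a polygon

For a function $F$ on $[0,k]$, write
$$\Xi_i(F)=\sum_{(i-1)m<j\le im}\ \sum_rI_{0,F(j)}(r)\,\xi(j,r).$$
Let $F$ now be the piecewise linear function with $F(im)=t_i$. Put $m_i=N_i(0)-N_{i-1}(0)$ for $i<p$, and $m_p=k_p^*$. Then $\sum_i m_i=k$ and $m_i=m+O(\rho)$.

By (5) and (9), the value of $x_i$ before truncation is
$$\begin{aligned}m_i+O(\eta)&+\sum_r\ \sum_{N_{i-1}(r)<j\le N_i(r)}I_{0,t_i}(r)\,\xi(j,r)\\&+\sum_r\sum_{j=1}^{k_i}I_{t_i,\ t_i+(t_{i-1}-t_i)(1-j/k_i)}(r)\ \xi(N_{i-1}(r)+j,r).\end{aligned}$$
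If we replace $N_{i-1}(r)$, $N_i(r)$ and $k_i$ by $(i-1)m$, $im$ and $m$, the two double sums add up to $\Xi_i(F)$. At each height, each of them runs over an interval of columns, and the replacement moves the endpoints of this interval by $O(\rho)$. The error is thus a sum with $O(\rho W)$ non-zero coefficients.

For each fixed value of $(t_{i-1},t_i,k_i)$, these coefficients are determined by lower levels. Lemma 3 applies to each value, so we may assume that for all polygons
$$x_i=m_i+\Xi_i(F)+O\big(k(v/K)^{3/4}\big)=m_i+\Xi_i(F)+o(m\theta^2v).\tag{17}$$
The same lemma allows us to assume $|\Xi_i(F)|\le C\rho$ and $|\sum_i\Xi_i(f)|\le C\rho$. No truncation then occurs, and
$$x_i=m+O(\rho),\qquad x=k+\sum_i\Xi_i(f)=k+O(\rho).\tag{18}$$

Next, $\Xi_i(F)-\Xi_i(f+g_i)$ has at most $m(|g_i-g_{i-1}|+2)$ terms. By Lemma 3 and Young's inequality, we may assume
$$\frac{|\Xi_i(F)-\Xi_i(f+g_i)|}{m\theta^2}\le C\sqrt{v\,|h_i-h_{i-1}|}+o(v)\le\frac\varepsilon4(h_i-h_{i-1})^2+o(v).\tag{19}$$

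Finally, for integer $g$, the process $g\mapsto\Xi_i(f+g)-\Xi_i(f)$ is a two-sided random walk. Each of its increments is a sum of $m$ copies of $\xi$, and different values of $i$ give independent walks. The theorem of Komlós, Major and Tusnády [10] couples the first $T$ partial sums of the $\xi$'s with a Brownian motion of variance $\sigma^2$, with maximal error at most $C(\log T+v)$ outside an event of probability $e^{-v}$. On a larger probability space there are thus independent Brownian motions $B_i$ for which we may assume
$$\Xi_i(f+g)-\Xi_i(f)=-\sigma m\theta^2B_i\big(g/(m\theta^4)\big)+O(\log k+v),\qquad|g|\le2W .$$
The error is $o(m\theta^2v)$ because $k\ge K^{1.9}$. Together with (17)–(19), this gives, for all polygons,
$$\left|\frac{\sum_ix_i-x}{k\theta^2}+\frac{\sigma\mathcal B(h)}p\right|\le\frac\varepsilon2\,\frac{\mathcal E(h)}p+o(v).\tag{20}$$

### 5.4. Expansion of the norm

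Define $s$, $z_i$ and $q_i$ by
$$s=\frac{Kt}k\in[-R,R],\qquad1+z_i=\frac K{K(k_i)}\,\frac{x_i}m,\qquad s+q_i=\frac{K(t_{i-1}-t_i)}m .$$
By homogeneity,
$$\Delta=\frac1{p\theta^2}\Big(\sum_i\nu(1+z_i,s+q_i)-p\,\nu(x/k,s)\Big).$$
We have $\sum_iq_i=0$ and $K/K(k_i)=(1-b\theta^2\log(k/k_i))^{-3/2}$. Moreover,
$$q_i=-\theta(h_i-h_{i-1})+o(\theta^2),\qquad z_i=\frac{x_i}m-1+\frac32b\,\theta^2\log p+O(\theta^2).\tag{21}$$
By (13) and (18), the numbers $z_i$ and $x/k-1$ are $o(1/p)$, and their squares are $o(v\theta^2)$.

Using (2), write
$$\nu(1+z,s+q)=\nu(1,s)+2\varphi(s)\,z+\partial_y\nu(1,s)\,q+\mathcal R(z,q).$$
Convexity gives $\mathcal R\ge0$. By (2) and Taylor's formula, there is $\delta>0$, depending only on $\varepsilon$, such that
$$|\mathcal R(z,q)-\varphi(s)q^2|\le\tfrac\varepsilon4\varphi(s)q^2+Cz^2\qquad\text{for }|z|,|q|\le\delta .$$
Call a polygon *flat* if $|q_i|\le\delta$ for all $i$. For a flat polygon, (20) and (21) give
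$$\left|\frac\Delta{2\varphi(s)}-\frac32b\log p+\frac{\sigma\mathcal B(h)-\mathcal E(h)}p\right|\le\varepsilon\,\frac{\mathcal E(h)}p+o(v).\tag{22}$$
The noise, the energy and the change of $K$ all carry the same factor $2\varphi(s)$. This is where the specific form of $\nu$ is used.

If the polygon is not flat, then $|q_i|>\delta$ for some $i$. Convexity gives $\mathcal R(0,q_i)\ge c$, and $|\mathcal R(z_i,q_i)-\mathcal R(0,q_i)|\le2|z_i|$. The other remainders are non-negative and the linear terms add up to $o(1)$. Hence
$$\Delta\ge\frac c{p\theta^2}\ge\log K.\tag{23}$$

### 5.5. Comparison with formula (7)

Discard the events where (7) fails for $\lambda\in\{1-\varepsilon,1,1+\varepsilon\}$. We show that (16) can be applied with
$$\pm\gamma\Delta\le-c_0\log K+o(v),\tag{24}$$
where $c_0>0$ depends only on $\mu$ and $\varepsilon$.

✓ *Lower sign.* Polygons which are not flat are covered by (23). For flat ones, (22) and (7) give
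$$\frac\Delta{2\varphi(s)}\ge\frac32b\log p-\mathcal M(1-\varepsilon)-o(v)=\frac32b_*\big(1+\varepsilon-(1-\varepsilon)^{-1/3}\big)\log p-o(v).$$
The bracket is positive for $0<\varepsilon<\frac12$. Since $\varphi(s)\geq\varphi(R)$, (24) holds for all polygons.

✓ *Upper sign.* If $v>p$, then $\log K=o(v)$ and the polygon $h=0$ satisfies (24).

If $v\le p$, let $h^*$ maximize $\sigma\mathcal B-(1+\varepsilon)\mathcal E$. The maximum is non-negative, so $\varepsilon\mathcal E(h^*)\le p\mathcal M(1)\le Cp^2$. Hence $|h_i^*-h_{i-1}^*|\le Cp$ and $|h_i^*|\le Cp^2$.

Round $h^*$ to the grid of allowed values, whose mesh is $\eta/(m\theta^4)\le K^{-0.45}$. This gives a flat polygon with $\max_i|g_i|=o(k/K)$, and changes $\mathcal E$ by $o(1)$. Outside an event of probability $CK\exp(-cK^{0.45})\le e^{-v}$, each $B_i$ oscillates by at most $1$ on every subinterval of $[-p^3,p^3]$ of length $K^{-0.45}$. The rounding then changes $\mathcal B/p$ by at most $1$. Therefore
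$$\frac\Delta{2\varphi(s)}\le\frac32b\log p-\mathcal M(1+\varepsilon)+o(v)=\frac32b_*\big(1-\varepsilon-(1+\varepsilon)^{-1/3}\big)\log p+o(v).$$
The bracket is negative, so (24) holds for this polygon.

Now take $\beta\ge\max(1,16/c_0)$. By (16) and (24), either $Z(k,t)\le0$ or
$$Z(k,t)\le-\frac{c_0}2\log K+o(\beta u+6\log K)\le u$$
for $K_0$ large enough. This proves (10) for $k$. Together with Appendix B, it proves Proposition 5. ∎

## 6. Recovering the scaling limits

### 6.1. The half-plane

Apply (10) with $u=\varepsilon K^{2/3}\geq\varepsilon b\log(k/k_0)$. Since $\beta$ is arbitrary, the exceptional probability can be made smaller than any given power of $1/k$. Moreover $K(k)/K_*(k)\to(1\mp\varepsilon)^{3/2}$.

We may replace $x$ by $k$. If $|t|\le Rk/K$, Lemma 3 gives $|x/k-1|\le\varepsilon$ outside an event of probability $2e^{-cK}$. If $|t|>Rk/K$, both $\nu(x/K,t)$ and $\nu(k/K,t)$ are within $\varepsilon|t|$ of $|t|$. Finally, every large $k$ is within $p(k)$ of an admissible integer.

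Using both signs and (11), we conclude that for all $\varepsilon,A>0$, all large $k$ and all $t$,
$$\mathbb P\left(\Big|\frac{d((0,t),(k,0))}{\nu(k/K_*(k),t)}-1\Big|>\varepsilon\right)\le k^{-A}.\tag{25}$$

*Proof of Theorem 1.* We may assume $\varepsilon\leq1$. Write $w=w(L)$ and $W=\lceil7Aw\rceil$. Uniformly for $2\le k\le3AL$, we have $k/K_*(k)=k/K_*(L)+o(w)$. Use (25) for $k\ge\sqrt L$, and the trivial bounds $|t|\le d\le|t|+2k$ for smaller $k$. Outside an event whose probability is smaller than any power of $1/L$, we get
$$\big|d((0,r),(k,r'))-\nu(k/K_*(L),r-r')\big|\le\varepsilon w\quad\text{for all }k\le3AL,\ |r|,|r'|\le Aw.\tag{26}$$
These distances are at most $6Aw$, so (26) involves only heights above $-W$. We may therefore assume that it holds in the copies to the right of all the rays from $(j,-W)$ with $j\le AL$. By pushing, the distances in these copies are also distances in $\mathbb H$. By Lemma 4 we may assume as well that these rays deviate by at most $\varepsilon L$, since $e^{-cK_*(L)}$ is smaller than any power of $1/L$.

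Take two vertices $(j,r)$ and $(j',r')$ as in the theorem, with $j\le j'$. The ray from $((j-\lceil\varepsilon L\rceil)^+,-W)$ passes weakly to the left of both, at abscissas $j+O(\varepsilon L)$. Let $P$ be its vertex at height $r$. Then (26) gives
$$d(P,(j,r))=O(\varepsilon w),\qquad d(P,(j',r'))=\nu\big((j'-j)/K_*(L),\,r-r'\big)+O(\varepsilon w).$$
The triangle inequality concludes, since $\varepsilon$ is arbitrary. ∎

### 6.2. The cylinder

*Proof of Theorem 2.* We begin with (ii). Apply Theorem 1 and Lemma 4 around every height $r\le n$ and for every integer $L\in[n^\varepsilon,n]$, with $\varepsilon$ decreased and with windows much taller than $Aw(L)$. The total exceptional probability is smaller than any power of $1/n$. This remains true after conditioning the first tree to have $n$ edges, an event of probability at least $cn^{-3/2}$.

Now take $L=L_r$. The right side of the map cut along its seam is the ray from $(1,0)$. By Lemma 4, its abscissa stays close to $L$ throughout the window, which therefore contains neither the root nor the top. By pushing, the distances in the cut map agree there with those of $\mathbb H$, and Theorem 1 describes them.

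The seam is a geodesic, so a geodesic of $M_n$ can be chosen to meet it along at most one segment. The distance between two vertices $P$ and $P'$ is thus the smallest of three quantities: their distance in the cut map, the number
$$\min_{r''}\big[d(P,(0,r''))+d((L_{r''},r''),P')\big],$$
and the same number with $P$ and $P'$ exchanged. Only heights $r''=r+O(Aw(L))$ matter. The same formula gives the metric of $\mathcal C_1$ in terms of $\nu$ on $[0,1]\times\mathbb R$. This proves (ii).

For (i), the first $2r$ generations of the surviving tree have density $L_{2r}$ with respect to those of the unconditioned tree. Under this law, $L_r/r$ converges in distribution to $\sigma^2\Gamma/2$ [13]. For the unconditioned tree, $\mathbb EL_{2r}^2=1+2r\sigma^2$. By the Cauchy–Schwarz inequality, events of super-polynomially small probability keep this property under the change of measure.

The previous argument thus applies whenever $\sqrt r\le L_r\le r\log r$, in which case it involves only the first $2r$ generations. The map rescaled by $w(L_r)$ therefore converges to $\mathcal C_1$ in probability. It remains to note that $w(L_r)(\frac{2\alpha}3\log r)^{3/2}/r$ converges in law to $\Gamma/2$. ∎

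Formula (3) follows, because a horizontal circle of $\mathcal C_\ell$ has diameter $\nu(\ell/2,0)=\ell/\sqrt{2\pi}$.

### 6.3. The volume of balls

To prove (4), take $L=\varrho K_*(\varrho)$, so that $w(L)\sim\varrho$ and $L=o(\sqrt n)$. The height of the tree and the height of $V$ are both of order $\sqrt n$ in probability. In particular, only $o(n)$ vertices lie within $10L$ horizontal steps of the seam, and with high probability $V$ is not one of them.

By a union bound, Theorem 1 and Lemma 4 hold at scale $L$ in the copies to the right of all rays whose origin has both coordinates in $[0,n]$. We can then find two rays, starting a large multiple of $\varrho$ below $V$, which pass $(2+o(1))L$ steps to its left and to its right. They separate $V$ from the seam.

Apply Theorem 1 in the copy to the right of the first ray. Since $\nu(2,y)\geq2\sqrt{2/\pi}>1$, the ball of radius $\varrho$ around $V$ reaches neither ray. Up to $o(L\varrho)$ vertices, it consists of the vertices whose rescaled coordinates relative to $V$ lie in $\{\nu\le1\}$. The substitution $y=sx$ shows that this set has area $\int ds/\nu(1,s)^2$. ∎

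## 7. Conclusion

We have shown that a large causal map is locally a flat cylinder, whose metric solves the heat equation started from the vertical distance. The only quantity that is not explicit is $\alpha$, for which we know no closed form. Our proof needs an exponential moment, whereas [5] assumes only a finite variance. It also uses all the vertical edges, so it does not cover the variant of [5] which keeps only the tree and the horizontal edges. We expect the same limit in both cases.

Let us end with a speculation about the ensemble of [1, 9], which we have not proved. With $n$ faces and $q$ local maxima, one expects heights of order $n^{1/2}q^{-1/4}$ and level cycles of length $n^{1/2}$. Theorem 2 suggests that such a cycle can be travelled in about $n^{1/2}/(\log n)^{3/2}$ steps. The two scales meet when $q$ is of order $(\log n)^6$. This should be where the tree-like causal geometry gives way to that of the Brownian sphere.

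## Appendix A. A proof of the formula (7)

For $l>0$, let $\Psi(l)=p^{-1}\sup\{\mathcal B(h):\mathcal E(h)\le pl\}$. By Brownian scaling and (6),
$$\mathbb E\Psi(l)=\psi_p\,l^{1/4},\qquad\psi_p\sim4\Big(\frac{\alpha\log p}3\Big)^{3/4}.$$
If $\mathcal E(h)\le pl$, then $|h_i|\le p\sqrt{2l}$, so $\mathcal B(h)/p$ has variance at most $\sqrt{2l}$. The Gaussian concentration inequality gives
$$\mathbb P\big(|\Psi(l)-\psi_pl^{1/4}|>y\big)\le2\exp\big(-y^2/(2\sqrt{2l})\big).$$
By a union bound, with probability at least $1-e^{-v}$ we have, for all integers $l\ge1$ and all $\delta>0$,
$$|\Psi(l)-\psi_pl^{1/4}|\le Cl^{1/4}\sqrt{v+\log l}\le\delta l+C_\delta v^{2/3}.$$
Now $\mathcal M(\lambda)$ is within $\lambda$ of the supremum of $\sigma\Psi(l)-\lambda l$ over integers $l\ge1$. For any $\lambda'>0$,
$$\sup_{l>0}\big(\sigma\psi_pl^{1/4}-\lambda'l\big)=3\Big(\frac{\sigma\psi_p}4\Big)^{4/3}\lambda'^{-1/3}\sim\frac32\,b_*\lambda'^{-1/3}\log p,$$
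and restricting $l$ to positive integers changes this by at most $\lambda'$. Taking $\lambda'=\lambda\pm\sigma\delta$ with $\delta$ arbitrarily small gives (7), since $v\ge\log p\to\infty$. ∎

## Appendix B. A proof of the formula (10) for $k_0\le k\le k_1$

✓ *Lower sign.* Put $a=\lceil2k/(\varepsilon K)\rceil$, which is $O(K^{0.95})$ in this range. If $D(k,t)>a$, then
$$\gamma\nu(x/K,t)\le(1-\varepsilon)(|t|+2k/K)\le(1-\varepsilon^2)D(k,t),$$
so $Z\le0$. Since $Z\le2K^{2/3}$ in any case, it suffices to prove $\mathbb P(D(k,t)\le a)\le Ce^{-cK}$.

A path of length at most $a$ ending at $(k,0)$ stays at heights in $[-a,a]$. By Lemma 4, the ray from $(\lfloor k/2\rfloor,-a)$ passes to the left of $(k,0)$ outside an event of probability $Ce^{-cK}$.

Cut the region to the left of this ray into slices of $\lceil4\sigma^2a\rceil$ trees each. There are at least $cK$ such slices. By Chebyshev's inequality, each of them survives up to height $a$ with probability at least $\frac12$. Outside an event of probability $e^{-cK}$, at least a quarter of them survive.

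The two boundary rays of a surviving slice are disjoint at heights in $[-a,a]$, so the path needs at least one edge to cross it. Its length is then at least $cK/4>a$, a contradiction.

✓ *Upper sign.* We first show that $D_k^+/k\to0$, by the subadditive argument of [5]. Kingman's theorem gives $D_k^+/k\to\lambda$ almost surely, for some constant $\lambda$.

Let $\delta\in(0,1)$ and $r=\lceil\delta k\rceil$, and let $N$ be the abscissa at height $r$ of the ray from $(k,0)$. Going through level $r$ gives $D_k^+\le2r+D'_N$, where $D'$ is a copy of the process $D^+$. The variable $N-k$ is centred, with variance $\sigma^2kr$ and fourth moment $O((kr)^2)$. Hence $N\le(1-c\sqrt\delta)k$ with probability at least $c$. It follows that $\lambda\le2\delta+\lambda(1-c\sqrt\delta)$, and letting $\delta\to0$ gives $\lambda=0$.

Now fix $K_0$, and let $k\in[k_0,k_1]$. If $D_k^+\le\varepsilon k/(8K_0)$, the corresponding path obeys the height constraint. By (8) and (2),
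$$D(k,t)\le|t|+\frac{\varepsilon k}{4K}\le\gamma\,\nu(x/K,t),$$
so $Z\le0$. Choose $k_0$ so large that $\mathbb P(D_k^+>\varepsilon k/(8K_0))\le\exp(-2\beta(2K_0)^{5/3})$ for all $k\ge k_0$. Since $Z\le2K^{5/3}$ in any case, (10) follows. ∎
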